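# Steady knotted vortices of finite energy in an ideal fluid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct steady finite-energy solutions of the Euler equations in $\mathbb R^3$ whose vorticity is a sheet on the boundary of finitely many thin tubes. Every link type occurs among the tubes of a stationary solution. Every torus knot occurs as a single tube that translates and rotates rigidly through irrotational fluid, as Kelvin proposed in 1875.

## 1. Introduction

Kelvin [2] proposed that an ideal fluid, at rest at infinity and irrotational outside a thin closed tube, can carry a knotted vortex that moves without change of shape. We prove this in the class of vortex sheets.

Let $\xi=Ve_3+\Omega\,e_3\times x$. A *steady vortex link with velocity $\xi$* consists of finitely many disjoint solid tori $D_j$, with boundaries $\Sigma_j$, and a vector field $u$ that is $C^1$ up to $\Sigma_j$ from inside ($u^-$) and outside ($u^+$), such that

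$$\operatorname{div}u=0,\quad \operatorname{curl}u=0\ \text{ off }\textstyle\bigcup\Sigma_j,\qquad u=O(|x|^{-3}),\qquad (u^\pm-\xi)\cdot n=0\ \text{ on }\Sigma_j,\tag{1}$$

$$|u^--\xi|^2-|u^+-\xi|^2=c_j\ \text{ on }\Sigma_j,\qquad c_j\text{ constant}.\tag{2}$$

We also require that $u^+\ne u^-$ everywhere on $\Sigma_j$ and that the circulation around each tube is nonzero.

By (2), the Bernoulli pressure $u\cdot\xi-\frac12|u|^2+\frac12\sum c_j1_{D_j}$ is continuous. Hence transporting $u$ by the rigid motion generated by $\xi$ gives a finite-energy weak solution of the Euler equations, with constant density and without force or surface tension. Its vorticity is a measure supported exactly on the moving surfaces $\Sigma_j$.

**Theorem A.** For every link $L$ there is a steady vortex link with $\xi=0$ in which the cores of some of the tubes form a link isotopic to $L$. The other tubes are unknotted.

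**Theorem B.** For every torus knot there is a steady vortex link, with $V\Omega\neq0$, consisting of one tube of that knot type.

In both theorems the surfaces and the one-sided velocities can be taken of any prescribed finite smoothness.

### Previous results

- Enciso and Peralta-Salas [3] realized every link by vortex tubes of a smooth stationary flow in $\mathbb R^3$. These flows are Beltrami fields. Their vorticity fills space, and their energy is necessarily infinite [4].
- Stationary flows in solid tori of any knot type were constructed by Enciso, Luque and Peralta-Salas [5] (piecewise smooth) and by Enciso, Peñafiel-Tomás and Peralta-Salas [6] (smooth). They need a wall or, in the free-boundary version of [5], an external sheet on which force balance is not imposed.
- Convex integration gives compactly supported stationary flows that are only Hölder continuous [7].
- To our knowledge, all previous piecewise regular steady flows of finite energy in $\mathbb R^3$ are axisymmetric [8–11], or are disjoint unions of compactly supported axisymmetric flows. They can contain knotted vortex lines, but their vortex cores are unknotted.
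- Rigidly moving torus knots are known in filament models, by Kida [12] and Keener [13]. For the Euler equations, solutions concentrating on moving filaments have been constructed near circles and helices; see the account in [14].

What is new is the combination of knotted cores, compactly supported vorticity, finite energy and exact force balance in all of $\mathbb R^3$. Our velocities jump across the sheets, and the cores carry a fast axial jet. We do not claim globally smooth solutions or stability, and Theorem A uses auxiliary tubes.

### Method

We use the idea of Meyer, Niebel and Seis [1]: enclose a simple interior flow by a vortex sheet in a potential flow, and solve the Bernoulli jump condition for the shape by linearizing it with Dirichlet-to-Neumann maps. In [1], surface tension makes this equation elliptic. Here ellipticity comes from making the two flows cross, axial inside and azimuthal outside, as in the sharp-boundary pinch of plasma physics.

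The long bending modes remain degenerate. They obey a filament equation of Moore–Saffman type [15]. Sections 2 and 3 show that every nondegenerate filament equilibrium gives an exact solution, and Section 4 deduces Theorem B. For Theorem A, we use that a weak filament follows the orbit of a charged particle in the field of the other filaments. We steer this orbit by bouncing it off vortex rings (Sections 5–7).

## 2. Filament equilibria

For an embedded closed curve $\gamma$ with unit tangent $t$ and curvature vector $\kappa$, put

$$B[\gamma](x)=\frac12\oint\frac{d\gamma\times(x-\gamma)}{|x-\gamma|^3},\qquad B^*[\gamma](s)=\lim_{\sigma\to0}\Big(B_\sigma(s)+\tfrac12\log\sigma\;t\times\kappa\Big).$$

Here $B_\sigma(s)$ is the same integral at $x=\gamma(s)$, with the arc of half-length $\sigma$ about $s$ removed.

Let $x=\gamma(s)+re_r$, where $e_r$ is a unit normal, and let $e_\theta=t\times e_r$. With $h$ the arclength from $s$ and $R^2=r^2+h^2$, Taylor's formula gives the integrand of $2B$ as

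$$\frac{re_\theta}{R^3}+\frac{3r^2h^2(\kappa\cdot e_r)e_\theta}{2R^5}+\frac{rh\,\kappa\times e_r}{R^3}+\frac{h^2\,t\times\kappa}{2R^3}+Q,\qquad |Q|+R|\partial_rQ|\le C.$$

Integrating, we obtain

$$B[\gamma](x)=\frac{e_\theta}r+\frac{\kappa\cdot e_r}2e_\theta+\frac12\Big(\log\frac2r-1\Big)t\times\kappa+B^*[\gamma]+O(r|\log r|),\tag{3}$$

uniformly for curves that are uniformly embedded and bounded in $C^3$.

A *system* is a finite family of disjoint smooth embedded closed curves $\gamma_j$, with real strengths $g_j$ and tensions $\mu_j$. It is an *equilibrium* if all the normal fields

$$\mathcal E_j=\mu_j\kappa_j+t_j\times\Big(g_jB^*[\gamma_j]+\sum_{i\ne j}g_iB[\gamma_i]-\xi\Big)$$

vanish.

Parametrize the curves of an equilibrium by arclength, fix smooth orthonormal normal frames, and write nearby curves as normal graphs $q=(q_j)$. Normal fields on nearby curves are identified with their components in the Gram–Schmidt frames. Put $\mathcal L=D\mathcal E(0)$.

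Let $\mathfrak k$ be the space of Killing fields commuting with $\xi$. The normal parts $\zeta^\perp$ of fields $\zeta\in\mathfrak k$ lie in $\ker\mathcal L$. The equilibrium is *nondegenerate* if they exhaust the kernel and all $g_j\ne0$. Write $\mathfrak k=\mathfrak k_0\oplus\mathfrak k_1$, where $\mathfrak k_0$ consists of the fields tangent to all the curves.

Every system satisfies

$$\sum_jg_j\oint_{\gamma_j}\mathcal E_j\cdot\zeta\,ds=0\qquad(\zeta\in\mathfrak k).\tag{4}$$

Indeed, $\oint\kappa\cdot\zeta=-\oint t\cdot\nabla_t\zeta=0$. Also $\oint(t\times\xi)\cdot\zeta=0$, because $\xi\times\zeta$ is curl-free. For the Biot–Savart terms, use the invariance under rigid motions of

$$\sum_{i,j} g_ig_j\oint\!\!\oint(|\gamma_i-\gamma_j|^2+\sigma^2)^{-1/2}\,d\gamma_i\cdot d\gamma_j.$$

As $\sigma\to0$, the regularized self-induced field is $B^*+c(\sigma)\,t\times\kappa+o(1)$, with $c(\sigma)$ constant along the curve. The middle term again contributes a multiple of $\oint\kappa\cdot\zeta=0$.

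The following splitting is like the one used for the Möbius energy [16].

**Lemma 1.** Let $\nu_j$ be the speed of the graph $q_j$. For $a>1/2$ and small $q$,

$$\mathcal E_j(q)=A_j(s,q_j,q_j')\Big[\mu_jq_j''-g_j\Lambda q_j-\tfrac12g_j(\log\nu_j)q_j''+R_j(q)\Big].$$

The matrix $A_j$ is smooth and equals $I$ at $q=0$. The Fourier multiplier $\Lambda$ has symbol $\frac12m^2\log(1+|m|)+O(m^2)$. The map $R_j:H^{a+7/4}\to H^a$ is smooth, and is affine in the strengths and tensions. Its derivative at $0$ is bounded between these spaces for every $a\ge0$.

*Proof.* Let $\gamma$ have period $\ell$ and speed $\nu$. Put

$$\Psi(p)=\frac p{|p|^3},\qquad p_h=\frac{\gamma(\cdot+h)-\gamma}h,\qquad K_h\gamma=\frac{h(\gamma'(\cdot+h)-p_h)}{2|h|^3}.$$

The Biot–Savart integrand on the curve is $\Psi(p_h)\times K_h\gamma$. Define

$$\Lambda\gamma=\lim_{\sigma\to0}\Big(\int_{\sigma<|h|<\ell/2}K_h\gamma\,dh+\tfrac12\log\sigma\,\gamma''\Big).$$

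For $|m|\ge1$, the derivative of its symbol is

$$-m\lim_{\sigma\to0}\Big(\int_\sigma^{\ell/2}\frac{\cos mh}h\,dh+\log\sigma\Big)=m(\log|m|+O(1)).$$

This gives the asymptotics of the symbol. It also shows that commutators of $\Lambda$ with smooth functions have order at most $3/2$. Now

$$B^*=\Psi(\gamma')\times\big(\Lambda\gamma+\tfrac12\log\nu\,\gamma''\big)+\int_{|h|<\ell/2}\big(\Psi(p_h)-\Psi(\gamma')\big)\times K_h\gamma\,dh.\tag{5}$$

Both $p_h-\gamma'$ and $\gamma'(\cdot+h)-p_h$ have $H^a$ norm at most $C|h|^{3/4}\|\gamma\|_{H^{a+7/4}}$. By embeddedness $p_h$ stays away from zero, and $H^a$ is an algebra. So the last integrand and all its Fréchet derivatives are $O(|h|^{-1/2})$ in $H^a$. In the first derivative at a smooth curve, all factors but one are smooth, so $a\ge0$ suffices.

The first term of (5) contributes $-g\nu^{-2}(\Lambda\gamma+\frac12\log\nu\,\gamma'')^\perp$ to $\mathcal E$, and $\kappa=\nu^{-2}(\gamma'')^\perp$. Commuting $\Lambda$ with the frame finishes the proof. ∎

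Thus $\mathcal L$ is a relatively compact perturbation of an invertible multiplier whose symbol has modulus at least $c(1+m^2)$. It has index zero and smooth kernel. At a nondegenerate equilibrium, differentiating (4) identifies its range. So there is a linear map $f\mapsto(q,\zeta)$, with $\zeta\in\mathfrak k_1$, such that

$$(\mathcal Lq)_j=f_j+\zeta^\perp/g_j,\qquad \|q\|_{H^{a+2}}+|\zeta|\le C_a\|f\|_{H^a}\quad(a\ge0).\tag{6}$$

**Lemma 2 (adding a weak filament).** Take a nondegenerate equilibrium, possibly empty, and let $v=\sum g_jB[\gamma_j]-\xi$. Let $\gamma_0$ be an embedded closed curve, not a circle and disjoint from the others, that solves

$$\mu_0\kappa+t\times v=0,\qquad\mu_0>0.\tag{7}$$

Suppose that its *Jacobi kernel*, the kernel of the linearization of (7) on normal fields, is $\{\zeta^\perp:\zeta\in\mathfrak k_0\}$. Then for small $g_0>0$ the enlarged system is $C^2$-close to a nondegenerate equilibrium with the same strengths and tensions.

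*Proof.* We first solve $\mathcal E_0=\zeta_0^\perp$ and $\mathcal E_j=\zeta_1^\perp/g_j$ for $j\neq0$, with unknowns $q\in H^3$ and $\zeta_i\in\mathfrak k_i$.

Let $M_0=\mu_0(\partial^2-1)-g_0\Lambda$. For $j\ne0$, let $M_j$ be $\mu_j\partial^2-g_j\Lambda$, changed on finitely many modes so as to be invertible. For small $g_0\ge0$, the symbol of $M_0$ has modulus at least $\mu_0(1+m^2)/2$. Hence $M_0^{-1}:H^{5/4}\to H^3$ and $g_0M_0^{-1}:H^1\to H^3$ are norm-continuous in $g_0$. After multiplication by $M_j^{-1}A_j^{-1}$, the equations and their derivatives in the unknowns are therefore continuous down to $g_0=0$.

At $g_0=0$ the derivative is block triangular. The old block is onto by the argument for (6). The new block is onto because (7) is variational, so that its linearization is symmetric. The implicit function theorem gives a solution that tends to zero with $g_0$.

Testing (4) with $\zeta_1$ gives $|\zeta_1|\le Cg_0|\zeta_0|$. Testing it with $\zeta_0$, whose normal part on the old curves is $o(1)|\zeta_0|$, gives $g_0|\zeta_0|\le o(1)|\zeta_1|$. So both multipliers vanish.

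For smoothness, reparametrize by arclength. If the curves are in $H^a$ with $a\ge3$, then (5) and the equation give $(\mu\gamma''-g\Lambda\gamma)^\perp\in H^{a-7/4}$. The tangential part is quadratic in differences of $\gamma'$, because $\gamma'(s)\cdot\gamma'(s')=1-\frac12|\gamma'(s)-\gamma'(s')|^2$. So it obeys the same estimate as the integral in (5). Hence $\gamma\in H^{a+1/4}$, and we iterate.

Finally, the kernel has dimension at most $\dim\mathfrak k$ by upper semicontinuity. The Killing fields supply that many elements. ∎

## 3. From filaments to vortex sheets

**Theorem C.** Every nondegenerate equilibrium gives, for all small $\varepsilon$, a steady vortex link with velocity $\xi$. Its tubes have radius $\varepsilon(1+o(1))$ and circulations $2\pi g_j$, and their cores tend to $\gamma_j$ in $C^3$. Any finite smoothness can be prescribed.

### 3.1. Expansion of the jump

Fix an integer $k\ge3$, and define $w_j>0$ by

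$$w_j^2=\log(2/\varepsilon)-\tfrac12+2\mu_j/g_j.$$

We write $O(\varepsilon^{a-})$ for a quantity that is $O(\varepsilon^{a'})$ for every $a'<a$, and we usually omit $j$.

Let $\gamma$ be the normal graph $q$, with frame $n_1,n_2$. In this section $z=s/\varepsilon$ and $y=r(\cos\theta,\sin\theta)$. The norm $\|\cdot\|_a$ is the supremum of the $H^a$ norms over $z$-intervals of unit length.

Given $\eta(\theta,z)$, extend it to $\tilde\eta(y,z)$, supported in $\frac12<r<2$, with $\|\tilde\eta\|_{k+1}\le C\|\eta\|_{k+1/2}$. In units of $\varepsilon$, the tube is the image of $\{r\le1\}$ under

$$X(y,z)=\varepsilon^{-1}\gamma(\varepsilon z)+(1+\tilde\eta)(y_1n_1+y_2n_2).$$

Define $u$ by solving (1) as follows. Outside, $u=\sum g_iB[\gamma_i]+\nabla\Phi$, where $\Phi$ is the decaying solution of a Neumann problem. Its data have zero flux, so $u=O(|x|^{-3})$. Inside, $u$ is the unique solution for which $u-\xi$ has flux $\pi\varepsilon gw$ along the tube. Put

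$$v^\pm=\varepsilon g^{-1}(u^\pm-\xi),\qquad F=|v^-|^2-|v^+|^2.$$

Let $\mathcal D$ act on $e^{i(n\theta+\lambda z)}$ by the symbol

$$D=\frac{w^2\lambda^2}{\alpha^-}+\frac{n^2}{\alpha^+}-1,\qquad \alpha^-=|n|+|\lambda|\frac{I_{|n|+1}}{I_{|n|}},\quad\alpha^+=|n|+|\lambda|\frac{K_{|n|-1}}{K_{|n|}}.$$

The Bessel functions are evaluated at $|\lambda|$, and $\alpha^\mp$ are the inner and outer Dirichlet-to-Neumann symbols of the cylinder. For $n=0$ the second term of $D$ is zero, and $D(0,0)=2w^2-1$.

**Proposition 3.** Suppose that

$$\|q\|_{C^1}\le\varepsilon^{0.9},\qquad\|q\|_{C^l}\le C_l\varepsilon^{3-l}\ \ (l\ge3),\qquad\|\eta\|_{k+1/2}\le\varepsilon^{1.1}.$$

Let $E$ be a normal field with $|E-\mathcal E(q)|+|\partial_z^lE|\le C_l\varepsilon$ for all $l\ge1$. Then, in the norm $\|\cdot\|_{k-1/2}$,

$$F=w^2-1-2\mathcal D\eta+\frac{4\varepsilon}gE\cdot e_r+O(\varepsilon^{2-}).$$

*Proof.* All lengths are in units of $\varepsilon$.

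**Inside.** Periodic fields $Z$ on the flat cylinder satisfy, uniformly in the period,

$$\|Z\|_k\le C\Big(\|\operatorname{curl}Z\|_{k-1}+\|\operatorname{div}Z\|_{k-1}+\|Z_r|_{r=1}\|_{k-1/2}+\sup_z\Big|\int Z_z\,dy\Big|\Big).\tag{8}$$

Otherwise local elliptic estimates, translation and compactness would give a nonzero bounded field on the infinite cylinder for which the right side vanishes. By separation of variables such a field is a constant multiple of $e_z$, and zero flux makes it zero.

Let $G$ be the metric pulled back by $X$, and put $A=\sqrt{\det G}\,G^{-1}=I+O(\varepsilon^{0.9})$. The pulled-back one-form $\beta$ of $v^-$ has $d\beta=O(\varepsilon^2)$. The field $A\beta$ is divergence-free and tangent to the boundary, with flux $\pi w$.

Let $\nabla\varphi^-$ be the periodic flat harmonic gradient with

$$\partial_r\varphi^-=\eta_z\ \text{ on }r=1,\qquad\int\partial_z\varphi^-\,dy=-\int\eta\,d\theta.$$

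By (8), $\|\nabla\varphi^-\|_k\le C\varepsilon^{1.1}$. Consider the closed form $\beta_0=w(\nu\,dz+d\varphi^-)$. With $\omega=n_1'\cdot n_2$ and $Y=\tilde\eta y$,

$$w^{-1}A\beta_0=\frac{\partial_z-\varepsilon\omega\partial_\theta}{1-\varepsilon\kappa\cdot y}+(\operatorname{div}Y)e_z-\partial_zY+\nabla\varphi^-+O(\varepsilon^2).$$

The first term is tangent, with divergence $O(\varepsilon^2)$ and flux $\pi+O(\varepsilon^2)$. The next three together are tangent and divergence-free, with zero flux. Applying (8) and absorbing $A-I$ gives $\|\beta-\beta_0\|_k=O(\varepsilon^{2-})$. On the boundary, therefore,

$$|v^-|^2=w^2\big(1+2\partial_z\varphi^-+2\varepsilon\kappa\cdot e_r\big)+O(\varepsilon^{2-}).\tag{9}$$

**Outside.** Define a normal field $W$ by $(2w^2-1)\kappa+4t\times W=4E/g$. Then $W=O(|\log\varepsilon|)$, and all its $z$-derivatives are $O(\varepsilon^{1-})$.

Let $b=\varepsilon g^{-1}(\sum g_iB[\gamma_i]-\xi)$. In the coordinates with $\eta=0$, on $\frac12\le r\le3$, formula (3) and the choice of $w$ give

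$$b^\perp=\frac{e_\theta}r+\varepsilon\Big(\frac{\kappa\cdot e_r}2e_\theta-\frac{\log r}2\,t\times\kappa+W\Big)+O(\varepsilon^{2-}),\qquad b\cdot t=O(\varepsilon^{1-}).$$

All derivatives of the errors are bounded, because $b$ is harmonic and bounded on a larger shell. By interpolation, these estimates hold in every $C^l$.

Let $\varphi^+$ be the decaying flat harmonic function on $r>1$ with $\partial_r\varphi^+=\eta_\theta$. Its odd part with respect to any plane $\theta=\theta_0$ is at most $C\|\eta\|_{C^2}|\sin(\theta-\theta_0)|/r$ in modulus, by the maximum principle. Its angular mean is zero. Hence $|\varphi^+|\le C\varepsilon^{1.1}/r$, with the corresponding elliptic estimates for derivatives.

Let $\tilde W(r,\cdot)$ be $W$ mollified in $z$ at scale $r$. Then $\tilde W-W=O(\varepsilon^{1-}r)$ and $\nabla^l\tilde W=O(\varepsilon^{1-}r^{1-l})$ for $l\ge1$. Transplant the function

$$g\big(\varphi^++\varepsilon\tilde W\cdot e_r/r\big)$$

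by $X$, cut it off at $r\sim r_0/\varepsilon$ with $r_0$ small and fixed, and sum over the tubes. Call the result $\Phi_0$.

For $r\ge2$, the Laplacian differs from the flat one by $O(\varepsilon r)\nabla^2+O(\varepsilon^{0.9})\partial_z^2+O(\varepsilon)\nabla$. For $r<2$ the coefficients have a further error $O(\varepsilon^{1.1})$. The unit normal is $e_r-\eta_\theta e_\theta-\eta_zt+O(\varepsilon^2)$. It follows that

$$\Delta(\Phi-\Phi_0)=O(\varepsilon^{2-})\,r^{-2}1_{r\le r_0/\varepsilon},\qquad\partial_n(\Phi-\Phi_0)=O(\varepsilon^{2-}).$$

These bounds hold pointwise, and also in $\|\cdot\|_{k-1}$ on $r<3$ and in $\|\cdot\|_{k-1/2}$, respectively.

We now construct a barrier. Let $H_1$ be the Newtonian potential of the density $r^{-2}1_{1/2\le r\le r_0/\varepsilon}$, summed over the tubes. This density is bounded, and its mass in a ball of radius $R\ge1$ is at most $CR|\log\varepsilon|$. So $H_1\le C|\log\varepsilon|^2$ and $|\nabla H_1|\le C|\log\varepsilon|$.

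Let $H_2$ be the integral of $1/|x-x'|$ over the rescaled curves. Outside the tubes $H_2\le C|\log\varepsilon|$, and comparison with the tangent line gives $\partial_nH_2=-2+o(1)$.

The maximum principle, with the barrier $H_1+C|\log\varepsilon|H_2$, gives $\Phi-\Phi_0=O(\varepsilon^{2-})$. Local Neumann estimates give the same bound for $\|\nabla(\Phi-\Phi_0)\|_k$ on $1<r<2$. On the boundary, therefore,

$$v^+\cdot e_\theta=1-\eta+\partial_\theta\varphi^++\varepsilon\big(\tfrac12\kappa\cdot e_r+2W\cdot e_\theta\big)+O(\varepsilon^{2-}),$$

and the other components are $O(\varepsilon^{1-})$. Thus

$$|v^+|^2=1+2(\partial_\theta\varphi^+-\eta)+\varepsilon(\kappa-4t\times W)\cdot e_r+O(\varepsilon^{2-}).\tag{10}$$

The maps $\eta\mapsto\partial_z\varphi^-$ and $\eta\mapsto\partial_\theta\varphi^+$ have symbols $-\lambda^2/\alpha^-$ and $n^2/\alpha^+$. Subtracting (10) from (9) finishes the proof. ∎

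### 3.2. Inverting the linear part

Let $\chi$ be a smooth even cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The multiplier $\Pi$ with symbol $1_{|n|=1}\chi(\lambda/\varepsilon^{0.4})$ selects the long bending modes.

**Lemma 4.** $\|\mathcal D^{-1}(1-\Pi)f\|_{k+1/2}\le C\varepsilon^{-0.81}\|f\|_{k-1/2}$.

*Proof.* We have $\alpha^\pm\le|n|+|\lambda|$, apart from the irrelevant $\alpha^+$ at $n=0$. If $|n|+|\lambda|\ge2$, the Cauchy–Schwarz inequality gives

$$D\ge\frac{|n|+|\lambda|}{1+w^{-2}}-1\ge\frac{|n|+|\lambda|}4.$$

If $n=0$, then $\alpha^-\le\lambda^2/2$ and $D\ge2w^2-1$. So Plancherel's theorem handles the part with symbol $1-1_{|n|=1}\chi(\lambda)$. Passing through the global Sobolev norms costs a factor $C\varepsilon^{-1/2}$.

It remains to treat $|n|=1$ and $\varepsilon^{0.4}\le|\lambda|\le2$. There $\alpha^+-1\le\lambda^2(\log|\lambda|^{-1}+C)$. Since $w^2=|\log\varepsilon|+O(1)$,

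$$D\ge\lambda^2\Big(\frac{w^2}{1+|\lambda|}-\log\frac1{|\lambda|}-C\Big)\ge\lambda^2,\qquad|\partial_\lambda D|\le Cw^2|\lambda|.$$

The remaining symbol $M=(\chi(\lambda)-\chi(\lambda/\varepsilon^{0.4}))/D$ thus satisfies $|M|\le C\lambda^{-2}$ and $|M'|\le Cw^2|\lambda|^{-3}$. Its kernel has $L^1$ norm at most $C\|M\|_{L^2}^{1/2}\|M'\|_{L^2}^{1/2}\le Cw\varepsilon^{-0.8}$. On these bounded frequencies all the norms $\|\cdot\|_a$ are equivalent. ∎

### 3.3. Proof of Theorem C

Let $f=(f_j)$ range over the ball $\|f\|_{k-1/2}\le\varepsilon^{1.99}$. Write $\Pi f=4\varepsilon g^{-1}\hat f(s)\cdot e_r$. Then $|\hat f|\le C\varepsilon^{0.99}$, and the $s$-frequencies of $\hat f$ are at most $2\varepsilon^{-0.6}$. Using (6), define $\eta$, $q$, $\zeta$ and $E$ by

$$\eta=-\tfrac12\mathcal D^{-1}(1-\Pi)f,\qquad\mathcal Lq=\hat f+\zeta^\perp/g=E.$$

Then $\|\eta\|_{k+1/2}\le C\varepsilon^{1.18}$ and $\|q\|_{H^{a+2}}\le C_a\varepsilon^{0.99-0.6a}$.

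The embedding $H^{l+0.6}\subset C^l$ gives the hypotheses on $q$ in Proposition 3, and $\|q\|_{C^3}\le C\varepsilon^{0.03}$. By Lemma 1, $\mathcal E$ is smooth from $H^{2.7}$ to $H^{0.6}$, so

$$|\mathcal E(q)-E|\le C\|q\|_{H^{2.7}}^2\le C\varepsilon^{1.14}.$$

The $z$-derivatives of $E$ are $O(\varepsilon^{1.39})$. Proposition 3 now gives

$$F=w^2-1+\frac{4\varepsilon}{g^2}\zeta^\perp\cdot e_r+f+\mathcal N(f),\qquad\|\mathcal N(f)\|_{k-1/2}=O(\varepsilon^{2-}).$$

So $-\mathcal N$ maps the ball into itself. The ball is convex and compact in $L^2$. The map is continuous in that topology, because convergence within the ball implies $C^2$ convergence of the surfaces. Schauder's theorem gives a fixed point, for which

$$|u^--\xi|^2-|u^+-\xi|^2=c_j+4\varepsilon^{-1}\zeta^\perp\cdot e_r.$$

It remains to show that $\zeta=0$. Put $p=u\cdot\xi-\frac12|u|^2$. Since $[\xi,\zeta]=0$, the field $(u\cdot\zeta)(u-\xi)+p\zeta$ is divergence-free off the sheets.

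The part of this field that is linear in $u$ is $u\times(\zeta\times\xi)$. Near infinity this is a cross product of two gradients, so it has no flux through large spheres. The rest is $O(|x|^{-5})$. The divergence theorem gives $\sum\int_{\Sigma_j}(p^--p^+)\,\zeta\cdot n=0$, and hence

$$0=\sum_j\int_{\Sigma_j}(\zeta^\perp\cdot e_r)(\zeta\cdot n)=\pi\varepsilon\Big(\sum_j\oint|\zeta^\perp|^2\,ds+o(1)|\zeta|^2\Big).$$

As $\zeta\in\mathfrak k_1$, this forces $\zeta=0$, which proves (2). Finally, $u^+-u^-=\varepsilon^{-1}g(e_\theta-wt+o(1))$ does not vanish, and $k$ was arbitrary. ∎

## 4. Proof of Theorem B

From now on $(\rho,\phi,z)$ are cylindrical coordinates in $\mathbb R^3$. Up to reflection, a torus knot has type $(M,N)$ with $1\le M<N$ coprime.

Take $V=-1$ and $\mu_0=1$. We will apply Lemma 2 to the empty system and then use Theorem C. So we need a unit-speed solution of $\gamma''=\gamma'\times\xi$, of type $(M,N)$, whose Jacobi kernel is spanned by the normal parts of $e_3$ and $e_3\times x$. Such curves are Kida's [12]; we must verify their nondegeneracy.

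Put $\rho^2=1+2y$. The equation integrates to

$$z'=a+\Omega y,\qquad\rho^2\phi'=1-c+y,\qquad y'^2=(1+2y)\big(1-(a+\Omega y)^2\big)-(1-c+y)^2,$$

with constants $a,c$. The unit circle corresponds to $a=c=0$.

Let $Z$ and $\Delta\phi$ be the increments of $z$ and $\phi$ over one period of $y$. They are contour integrals around the two small roots of the cubic, so they are analytic in $(a,c,\Omega)$ near $a=c=0$.

Put $\omega^2=1+\Omega^2$. To first order in $(a,c)$,

$$y''=c-a\Omega-(\omega^2+4a\Omega)y-3\Omega^2y^2,$$

and the squared amplitude is $2c/\omega^2$. The averages over a period are therefore

$$\langle y^2\rangle=\frac c{\omega^2},\qquad\langle y\rangle=\frac{c-a\Omega}{\omega^2}-\frac{3\Omega^2c}{\omega^4},\qquad\langle\phi'\rangle=1-c-\langle y\rangle+2\langle y^2\rangle.$$

The oscillator $y''+\omega^2y+\alpha y^2=0$ with small amplitude $A$ has frequency shift $-5\alpha^2A^2/(12\omega^3)$ to leading order [17, §28]. So, to first order, the frequency of $y$ is

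$$\omega\Big(1+\frac{2a\Omega}{\omega^2}+\frac{3\Omega^2(c-a\Omega)}{\omega^4}-\frac{15\Omega^4c}{2\omega^6}\Big).$$

To the same order, $\langle z'\rangle=a/\omega^2+\Omega(1-2\Omega^2)c/\omega^4$. Hence $\partial_aZ\ne0$, and on $\{Z=0\}$ we obtain

$$a=\frac{\Omega(2\Omega^2-1)}{\omega^2}c+O(c^2),\qquad\Delta\phi=\frac{2\pi}\omega\Big(1+\frac{3\Omega^4(1+2\Omega^2)}{2\omega^6}c+O(c^2)\Big).\tag{11}$$

For small $c>0$, the implicit function theorem gives $\Omega$ near $\sqrt{N^2/M^2-1}$ with $Z=0$ and $\Delta\phi=2\pi M/N$.

The meridian curve $(y,z)$, centred and rescaled by $c^{-1/2}$, converges in $C^1$ to an ellipse, because $z'=\Omega y+O(c)$. Also $\phi'>0$. So $\gamma$ is an embedded $(M,N)$ curve on a torus of revolution.

Near $\gamma$, the return map to a section $\{y'=0\}$ is

$$(a,c,z,\phi)\mapsto(a,\ c,\ z+NZ,\ \phi+N\Delta\phi).$$

By (11), $\partial(Z,\Delta\phi)/\partial(a,c)$ is invertible. So the only fixed vectors of the differential of this map are translation and rotation. This proves Theorem B. ∎

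## 5. Stationary rings in prescribed positions

From now on $\xi=0$. A *ring* is a circle about the $z$-axis, identified with a point $x=(\rho,z)$ of the meridian half-plane.

**Proposition 5.** Given distinct rings $x_1,\dots,x_N$ in $\{z>0\}$, there is a nondegenerate equilibrium consisting of one ring arbitrarily close to each $x_i$, together with further rings arbitrarily close to the plane $z=0$.

*Proof.* The field of a ring $x'$ is $\rho^{-1}(-\psi_ze_\rho+\psi_\rho e_3)$, with $\psi=G(\cdot,x')$. The classical stream function $G$ is symmetric. Near the diagonal it equals $\alpha\log|x-x'|+\beta$, with $\alpha,\beta$ smooth and $\alpha(x,x)=-\rho$.

For a system of rings, we use the radial equations to define the tensions. The remaining equations are

$$\sum_{j\ne i}g_j\,\partial_zG(x_i,x_j)=0.\tag{12}$$

They hold automatically for coplanar rings. The sum of their left sides, with weights $g_i$, is always zero.

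On the mode $e^{im\phi}$, the operator $\mathcal L$ is a matrix $\mathcal L_m$ that is analytic in the positions and strengths. Nondegeneracy means that each kernel has its least possible dimension: $1$ for $m=0$, $2$ for $m=1$, and $0$ for $m\ge2$.

**Step 1: one ring.** Take $\rho=g=1$ and $R=2|\sin(h/2)|$. Here $\mathcal E=t\times(B^*-\mu\,t\times\kappa)$. For nearby curves parametrized by $\phi$,

$$B^*-\mu\,t\times\kappa=\frac12\int_{-\pi}^\pi\Big[\frac{\gamma'(\phi+h)\times(\gamma(\phi)-\gamma(\phi+h))}{|\gamma(\phi)-\gamma(\phi+h)|^3}-\frac{1-\cos h}{R^3}\,t\times\kappa\Big]dh+\frac{\log\nu}2\,t\times\kappa.$$

Linearizing gives $\mathcal L_m=\operatorname{diag}(a_m,-b_m)$ in the frame $(e_\rho,e_3)$, where

$$2a_m=1+\int\frac{m\sin h\sin mh-(1-\cos mh)-(m^2-\frac12+\frac12\cos mh)(1-\cos h)}{R^3}\,dh,$$

$$2b_m=\int\frac{\cos h\,(1-\cos mh)-m\sin h\sin mh+m^2(1-\cos h)}{R^3}\,dh.$$

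Put $S_m=\sum_{j=1}^m(2j-1)^{-1}$, and integrate over $\sigma<|h|<\pi$, dropping terms that vanish with $\sigma$. Then $C_m:=\int R^{-1}\cos mh=C_0-4S_m$. Using $(1/R)'=-R^{-3}\sin h$ and $R^{-3}=\frac12(1/R)''+\frac1{8R}$, integration by parts gives

$$\int\frac{\sin h\sin mh}{R^3}=m(C_m+2),\qquad\int\frac{1-\cos mh}{R^3}=\frac{m^2C_m+3m^2+S_m}2.$$

Therefore

$$4a_m=m^2+2-(4m^2-1)S_m,\qquad4b_m=(4m^2-3)S_m-m^2.$$

Only $b_0$, $a_1$ and $b_1$ vanish, so one ring is nondegenerate.

**Step 2: coplanar rings.** A ring of strength zero, at a point where the ambient stream function has $\psi_z=0$, is a critical point of $\int(\psi-\mu|\gamma_\phi|)\,d\phi$ with $\mu=\psi_\rho$. It does not act on the other rings, so $\mathcal L_m$ is block triangular. Its diagonal block is

$$\rho^{-2}\big(\rho\nabla^2\psi-m^2\psi_\rho I\big).\tag{13}$$

Far from the unit ring and in its plane, the dipole expansion gives $\rho\nabla^2\psi/\psi_\rho\to\operatorname{diag}(-2,3)$. So (13) is invertible there for all $m$.

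Thus all kernels are minimal for the unit ring together with any number of distant coplanar rings of strength zero. For each $m$, minimality is the nonvanishing of some analytic minor. Hence almost every coplanar system is nondegenerate.

**Step 3: interpolation.** We claim that systems in the plane $z=0$ realize arbitrary values of $(\psi_z,\psi_\rho,\psi_{zz},\psi_{\rho z})$ at $x_1,\dots,x_N$.

Otherwise a nontrivial combination of these functionals, applied to $G(\cdot,x')$, gives a function $H(x')$ that vanishes for $z'=0$. The function $H\cos\phi/\rho$ is harmonic off the rings $x_i$ and decays at infinity. So it vanishes in the lower half-space, and then everywhere by analyticity. But the four derivatives of $\log|x-x'|$ have linearly independent singularities, so all coefficients vanish. This proves the claim.

Prescribe the values $(0,\rho_i,\frac12,0)$. Since $\psi_{\rho\rho}+\psi_{zz}=\psi_\rho/\rho$, this gives $\rho\nabla^2\psi/\psi_\rho=\frac12I$ at $x_i$. Perturb the coplanar system to a nondegenerate one. Near each $x_i$ there is still a point where $\psi_z=0$, $\psi_{zz}\ne0$, and (13) is invertible for all $m$.

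**Step 4.** Put rings of strength $\tau$ at these points. Fix all radii and the height of one coplanar ring, and omit the redundant equation (12) for that ring.

At $\tau=0$, the derivative of the other equations in the other heights is block triangular. It is invertible, by the nondegeneracy of the coplanar system and because $\psi_{zz}\neq0$. We obtain equilibria that depend analytically on $\tau$. All kernels are minimal at $\tau=0$, hence for all but countably many small $\tau$. ∎

## 6. Orbits that bounce off filaments

Fix a system with all $g_j\ne0$, and call its curves *wires*. With $\delta=1/\mu_0$, equation (7) reads

$$x''=-\delta\,x'\times v(x),\qquad|x'|=1.\tag{14}$$

For small $\delta$, orbits are nearly straight unless they come exponentially close to a wire.

A *billiard polygon* is an embedded closed polygon with the following properties.

- It meets the wires exactly at its vertices.
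- It is critical for length when the vertices slide along the wires. Equivalently, the two edge directions at each vertex have equal components along the wire.
- At each vertex, the two edges and the tangent to the wire are linearly independent.

Such polygons are studied in [18]. Bolotin [19] developed the idea of shadowing them by orbits of singular systems.

**Proposition 6.** Let $P$ be a billiard polygon. Suppose either that the Hessian of length is nondegenerate, or that all wires are rings and the kernel of the Hessian is spanned by rotation. Then for small $\delta$ there is an embedded closed orbit of (14) whose Jacobi kernel is, respectively, zero or spanned by rotation. As $\delta\to0$ it tends to $P$ uniformly, and smoothly away from the vertices. Near each vertex it is an unknotted arc.

*Proof.* **Coordinates.** Orient the wire near a vertex so that $g>0$, and put $\beta=g\delta$. Write

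$$x=\gamma(s)+e^\tau e_r(\theta),\qquad x'=f\,t+b(\cos\chi\,e_r+\sin\chi\,e_\theta),\qquad b=\sqrt{1-f^2}.$$

The expansion leading to (3) gives $v=ge^{-\tau}e_\theta+O(|\tau|)$. This estimate can be differentiated in $s,\theta,\tau$. After multiplying the vector field of (14) by $e^\tau/b$, we have $\dot\tau=\cos\chi$ and, up to errors $O(|\tau|e^\tau b^{-2})$,

$$\dot\theta=\sin\chi,\qquad\dot s=0,\qquad\dot f=-\beta\cos\chi,\qquad\dot\chi=-(1+\beta f/b^2)\sin\chi.\tag{15}$$

Put $I=f+\beta\tau$ and $T=(1-f)/\beta$, so that $\tau=T-(1-I)/\beta$. Suppose that $I$ stays in a compact subset of $(-1,1)$, that $T$ is bounded away from zero, and that $\tau<0$. Then $b^2\ge c\beta T$, and either $b\ge c$ or $\tau\le-c/\beta$. So the errors in (15), and their first derivatives in $(s,\theta,\tau,I,\chi)$, are $O(e^{\tau/2})$ uniformly in $\delta$.

**Scattering.** Start an orbit at closest approach, $\chi=\pm\pi/2$, with data $(s,\theta,I,T)$ in a compact subset of $\{|I|<1,\ T>0\}$. We claim that its two halves converge to the rays leaving and reaching $\gamma(s)$ with velocities

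$$It+\sqrt{1-I^2}\,e_r(\theta\pm\Theta(T))\qquad\text{and}\qquad It-\sqrt{1-I^2}\,e_r(\theta\mp\Theta(T)),\tag{16}$$

where

$$\Theta(T)=\int_0^\infty\big((1+h/T)e^{2h}-1\big)^{-1/2}dh.$$

More precisely, at a fixed, sufficiently negative level $\tau=\tau_1$, position and velocity converge in $C^1$ as functions of the data.

First follow either half until $T=\beta^{-2/3}$. This takes time $O(\beta^{-2/3})$. In the variables $(s,\theta,I,T,\chi)$, the main terms of (15) have bounded derivatives, and the errors are $O(e^{-c/\beta})$ in $C^1$. By Gronwall's inequality the errors can be discarded.

Without them, $e^T\sqrt{T(2-\beta T)}\sin\chi$ is conserved. Quadrature shows that the change of $\theta$ converges in $C^1$ to the one stated in (16). It also shows that the final value of $p=\tan\chi$ is $O(e^{-\beta^{-2/3}})$ in $C^1$.

From that level $\tau_2$ up to $\tau_1$, use $\tau$ as the independent variable and put $Y=(\theta,s,I)$. Then

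$$\frac{dp}{d\tau}=-(1+K)(1+p^2)p+O(e^{\tau/2}),\qquad\frac{dY}{d\tau}=(p,0,0)+O(e^{\tau/2}).$$

Here $K=\beta f/b^2$ satisfies $|K|+|\partial_IK|\le C\beta^{1/3}$.

Write this system in integral form, inverting $\partial_\tau+1$ in the first equation. Use the norm $4\|p\|_{L^1\cap L^\infty}+\|Y\|_{L^\infty}$, on the set where $p$ is small and $|I-I(\tau_2)|\le e^{\tau/4}$. For sufficiently negative $\tau_1$, the integral map is a contraction, uniformly in small $\delta$.

The error terms and their derivatives converge locally uniformly to those for $\delta=0$, and are dominated by $Ce^{\tau/2}$. So the fixed point and its derivatives in the data converge to those for $\delta=0$, $\tau_2=-\infty$ and $p(-\infty)=0$. That solution is the straight ray. The derivatives of $\tau_2$ are $O(1/\beta)$, which is harmless because the vector field is exponentially small at $\tau_2$. This proves the claim.

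Both halves move monotonically away from the wire, on opposite sides of the initial value of $\theta$. So they form an embedded unknotted arc.

**Matching.** We have $\Theta'>0$, $\Theta(0+)=0$ and $\Theta(\infty)=\pi/2$. So, for the appropriate sign, (16) is a local parametrization of the pairs of rays that obey the reflection law near a vertex of $P$.

Take four such parameters at each vertex. On a plane transverse to the middle of each edge, require the two half-orbits to have the same position and velocity. This is a square system of equations, and it converges in $C^1$ as $\delta\to0$.

The limit system says that the rays form a polygon critical for length. Its linearization has the same kernel as the Hessian of length. In the nondegenerate case we obtain a nondegenerate zero for small $\delta$. This is a closed orbit whose linearized return map has no nonzero fixed vector.

If all wires are rings, (14) conserves $\rho^2\phi'-\delta\psi$. Use this quantity as one of the four coordinates on the last plane. Its matching equation follows from the others, so omit it, and fix $s$ at one vertex. The reduced limit system is nondegenerate. We obtain a closed orbit whose Jacobi kernel has dimension at most one, and is therefore spanned by rotation. ∎

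## 7. Proof of Theorem A

We work in $U=\{1<\rho<2,\ 1<z<2\}$. The *angular momentum* of an oriented segment with unit direction $t$ is the constant $(x\times t)\cdot e_3$. The reflection law at a ring says that consecutive edges have equal angular momentum.

An edge from $(x,\phi)$ to $(x',\phi+\Delta)$, where $x,x'$ are meridian points, has length

$$\ell(\Delta)=\big(|x-x'|^2+2\rho\rho'(1-\cos\Delta)\big)^{1/2}.$$

Its angular momentum is $J=\ell'(\Delta)$. For short edges with $0<J<1/2$,

$$\ell''=\frac{\rho\rho'\cos\Delta-J^2}\ell>0,\qquad|x-x'|=\sigma\Delta(1+O(\Delta)),\qquad\sigma=\rho\sqrt{\rho^2/J^2-1}.\tag{17}$$

**Step 1: zigzags.** Let $\phi\mapsto(c(\phi),\phi)$ be a smooth arc or closed curve with $0<|c'|<\sigma$. It can be uniformly approximated, with the same endpoints, by polygons whose edges all have angular momentum $J$.

To see this, put the even vertices on the curve, at angular spacing $2\Delta$. By (17), the meridian position of each intermediate vertex must lie on two approximate circles of radius $\sigma\Delta$, whose centres are about $2|c'|\Delta$ apart. These circles meet transversally. Always choose the intersection to the left of $c'$. Consecutive edges then have nonparallel meridian directions.

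These polygons can be put in general position. For fixed $J$, the meridian positions of the free vertices are subject to a single equation, which fixes the sum of the angular increments. By (17), its gradient with respect to each free vertex is nonzero. So any three free vertices can be moved independently, with a fourth compensating.

We can therefore remove every coincidence of the following kinds that involves a free vertex: the ring through a vertex meets a nonincident edge, or two consecutive edges have parallel meridian directions.

**Step 2: a polygon that breaks the symmetry.** Apply Step 1 to a curve that goes once around the axis and has $c'\neq0$. This gives an unknotted polygon $P_0$, which is a billiard polygon for the rings through its vertices. Its Hessian is $\sum\ell_i''(\dot\phi_{i+1}-\dot\phi_i)^2$, with kernel spanned by rotation.

Choose an edge $S$ of $P_0$. Choose generic interior points $p_i$ of $S$, one for each component of $L$.

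**Step 3: a polygonal link pinned to $S$.** By Alexander's theorem [20], every link is a closed braid. (It is also used in [6].) Represent $L$ by a smooth closed braid in $U$, with $c'\ne0$, whose $i$-th component passes through $p_i$. Choose $J$ so small that $|c'|<\sigma$.

At $p_i$, choose unit vectors $t^\pm$ of angular momentum $J$ that are mirror images in the plane spanned by $e_\phi$ and $S$. Choose them outside that plane, with $t^++t^-$ parallel to neither $S$ nor $e_\phi$. They satisfy the reflection law and the independence condition for the wire $S$.

Insert very short edges with directions $t^-$ and $t^+$ just before and after $p_i$. The remaining arcs of the braid need only a $C^1$-small change, and a further small change makes them disjoint from $P_0$. Replace these arcs by fine zigzags, in general position with respect to each other, the inserted edges and $P_0$.

The result is a polygonal braid $P$ of link type $L$. Its components are billiard polygons for the wire $S$ and the rings through all the vertices of $P_0$ and $P$ other than the $p_i$.

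Their Hessians are positive definite. Indeed, consider an inserted edge of length $\ell$. Let its endpoints slide along $S$ and along a ring, with parameters $s$ and $\phi$. The directions of the edge, of $S$ and of $e_\phi$ are independent, so the edge contributes at least $(c_0/\ell-C)(\dot s^2+\dot\phi^2)$, with $c_0>0$. This is positive for small $\ell$. Each other edge contributes $\ell_i''(\dot\phi_{i+1}-\dot\phi_i)^2$.

**Step 4: assembly.** Proposition 5 gives a nondegenerate equilibrium of rings that contains rings as close as we wish to all those used above. Its other rings lie outside $U$. The polygon $P_0$ persists, since it is nondegenerate modulo rotation.

By Proposition 6 and Lemma 2, we can add an unknotted filament close to $P_0$. The new equilibrium is nondegenerate and has $\mathfrak k_0=0$. Its wires are $C^2$-close to the rings and, near the points $p_i$, to $S$. Elsewhere the new filament is uniformly close to $P_0$.

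The components of $P$ therefore persist as billiard polygons with nondegenerate Hessians. Proposition 6 gives closed orbits near them, which have trivial Jacobi kernels and form a link of type $L$.

Add these orbits one at a time, using Lemma 2. At each step the orbits not yet added persist, because they are nondegenerate and the field near them changes arbitrarily little.

We obtain a nondegenerate equilibrium with $\xi=0$, consisting of a link of type $L$ and finitely many unknots. Theorem C completes the proof. ∎
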